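\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{remark}{Remark}[subsection]
\newcommand{\Ra}{\mathsf{R}}
\newcommand{\Lo}{\mathsf{L}}
\newcommand{\re}{\operatorname{Re}}
\title{Short geodesics and the eigenvalues above $1/4$\\ of hyperbolic surfaces of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
We show that, for small $s$, the minimum of $\lambda_{2g-2}$ over closed hyperbolic surfaces of genus $g$ and systole at least $s$ equals $\frac14+\pi^2/(\log(1/s)+O(1))^2$, with an error term independent of $g$. This is the first case of a sharp bound for the number of eigenvalues in a fixed interval extending beyond $1/4$. The bound takes every short geodesic into account, and it improves when the surface contains large embedded discs. The gap above $1/4$ also holds for surfaces with cusps. The proofs use holomorphic quadratic differentials in place of nodal sets.
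\end{abstract}

\textbf{Introduction.}
All our surfaces are connected and oriented. A {\it hyperbolic surface} is a quotient $S$ of the upper half-plane $\mathbb H$ by a discrete torsion-free subgroup of $\mathrm{PSL}(2,\mathbb R)$. The operator $\Delta=y^2(\partial_x^2+\partial_y^2)$ descends to $S$, and $\lambda$ is an {\it eigenvalue} if $\Delta f+\lambda f=0$ for some non-zero $f\in L^2(S)$. For closed $S$ we list the eigenvalues with multiplicity as $0=\lambda_0(S)<\lambda_1(S)\le\dots$, and we write $N_S(\lambda)$ for the number of them in $[0,\lambda]$.

\medskip
\textbf{Definition.} {\it The systole $s(S)$ is the least length of a closed geodesic of $S$. A primitive unoriented closed geodesic $\gamma$ is short if its length $\ell_\gamma$ is less than $1$. We denote by $S_K$ the set of points where the injectivity radius is at least $K$, and by $|S_K|$ its area.}

\medskip
Our first result determines how close $\lambda_{2g-2}$ can come to $1/4$. We write $\log^+=\max(\log,0)$.

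\medskip
\textbf{Theorem 1} {\it There is an absolute constant $K$ such that every closed hyperbolic surface $S$ of genus $g$ and systole $s$ satisfies
$$\lambda_{2g-2}(S)\ \ge\ \frac14+\frac{\pi^2}{(\log^+(1/s)+K)^2}.$$
Conversely, for every $g\ge2$ and $0<s<e^{-3}$ there is a surface of genus $g$ and systole $s$ with $\lambda_{2g-2}\le\frac14+\pi^2/(\log(1/s)-3)^2$.}

\medskip
Otal and Rosas \cite{O-R} proved that $\lambda_{2g-2}>1/4$, as Buser and Schmutz had conjectured. Mondal \cite{M} made this quantitative, with a gap of order $s^2/g^2$. Ballmann, Matthiesen and Mondal \cite{B-M-M1,B-M-M2} then showed that
$$\lambda_{2g-2}(S)>\Lambda(S)\ge\frac14+\frac{s^2}{|S|^2},$$
where the {\it analytic systole} $\Lambda(S)$ is the infimum of the first Dirichlet eigenvalues of discs and annuli in $S$. They also bounded $\Lambda(S)-1/4$ from above by a quantity of order $1/\log^2(1/s)$. Theorem 1 cannot be obtained by estimating $\Lambda(S)$, since $\Lambda(S)$ is close to $1/4$ as soon as $S$ contains one large embedded disc, whatever the systole.

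Theorem 1 is a special case of a counting inequality.

\medskip
\textbf{Theorem 2} {\it There is an absolute constant $K>3$ such that, for every closed hyperbolic surface $S$ of genus $g$ and every $0\le r\le\pi/K$,
\begin{equation}\label{upper}
N_S\Big(\frac14+r^2\Big)\le 2g-2-\frac{|S_K|}{K}+2\sum_{\gamma\ \mathrm{short}}\Big\lfloor\frac r\pi\Big(\log\frac1{\ell_\gamma}+K\Big)\Big\rfloor .
\end{equation}
If $S$ has a pants decomposition by geodesics of length at most $e^{-3}$, then for every $r\ge0$
\begin{equation}\label{lower}
N_S\Big(\frac14+r^2\Big)\ge 2g-2+2\sum_{\gamma\ \mathrm{short}}\Big\lfloor\frac r\pi\Big(\log\frac1{\ell_\gamma}-3\Big)\Big\rfloor .
\end{equation}}

For a degenerating family of fixed genus, the leading term $\frac{2r}{\pi}\sum\log(1/\ell_\gamma)$ is classical; see Wolpert \cite{W} and Ji and Zworski \cite{J-Z}. Those results carry an additive error, so they do not locate an eigenvalue of given index. Inequality (\ref{upper}) has no such error, and it gives the analogue of Theorem 1 for the higher eigenvalues.

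\medskip
\textbf{Corollary} {\it Let $k\ge2g-2$ and $n=1+\lfloor\frac{k-2g+2}{6g-6}\rfloor$, and suppose that $\log(1/s)\ge Kn$. Then the minimum $\lambda$ of $\lambda_k$ over closed hyperbolic surfaces of genus $g$ and systole at least $s$ satisfies
$$\frac{n\pi}{\log(1/s)+K}\ \le\ \sqrt{\lambda-1/4}\ \le\ \frac{n\pi}{\log(1/s)-3}.$$}

To state the estimate behind these results, recall the collar theorem \cite[Chapter 4]{Bu}. The short geodesics are simple and disjoint, so there are at most $3g-3$ of them. If $t$ is the signed distance to such a geodesic $\gamma$, the sets $\{\ell_\gamma\cosh t\le2\}$ are disjoint cylinders with metric $dt^2+\ell_\gamma^2\cosh^2t\,d\vartheta^2$, $\vartheta\in\mathbb R/\mathbb Z$. The {\it thin part} $\mathcal T$ is the union of the cylinders $\{\ell_\gamma\cosh t<1\}$, and the {\it thick part} is $S'=S\setminus\mathcal T$. Put
$$E(f)=\int_S\Big(|\nabla f|^2-\frac14|f|^2\Big).$$

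\textbf{Proposition 1} {\it There are absolute constants $c,K_0>0$ such that, for every closed hyperbolic surface $S$ of genus $g$, the inequality $E(f)\ge c\int_{S'}f^2$ holds on a subspace of $H^1(S)$ of codimension at most $2g-2-|S_{K_0}|/K_0$.}

\medskip
Here is an outline of the proof, which occupies \S1. To a $(1,0)$-form $u$ of low frequency we attach a holomorphic quadratic differential $Q(u)$, which depends quadratically on $u$. It is non-zero when $u\neq0$ has its spectrum below $1/4$. Comparing dimensions gives back the number $2g-2$, and this replaces the Borsuk--Ulam argument of \cite{Se,O-R}. The extremal forms look locally like $y^{-1/2}dz$, and such forms do fit into large embedded discs. To exclude them we impose additional equations on $u$. We make room for these by allowing $Q(u)$ to lie in a space of differentials which are locally far from being squares.

In \S2 we deduce Theorems 1 and 2 by separating variables in the collars. In \S3 we turn to surfaces with cusps. Mondal \cite{M} conjectured that on a finite area surface of type $(g,n)$, the cuspidal eigenvalue $\lambda^c_{2g-2+n}$ exceeds $1/4$ by an explicit amount depending only on the systole. Ballmann, Mondal and Polymerakis \cite{B-M-P} proved a related bound for pseudo-Laplacians, with a gap that depends on the surface.

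\medskip
\textbf{Theorem 3} {\it There is an absolute constant $K$ such that a finite area hyperbolic surface of type $(g,n)$ and systole $s$ has at most $2g-2+n$ eigenvalues, $0$ included, smaller than $\frac14+\pi^2/(\log^+(1/s)+K)^2$. In particular $\lambda^c_{2g-2+n}$, if it exists, is at least this number.}

\medskip
This proves the conjecture, except that we give no numerical value for $K$, because two of our lemmas are proved by compactness. We do not address the conjecture of Otal and Rosas that $\lambda^c_{2g-2}>1/4$.

\medskip
\textbf{Notation.} The letter $C$ and the symbol $O(\cdot)$ refer to absolute constants, and $C_R$ denotes a constant depending only on $R$. Their values may change from line to line. We write $B_r$ for a disc of radius $r$ in $\mathbb H$, $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_1$ for the $L^1$ norm.

\section{Lower bound for the energy on the thick part}
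This section is devoted to Proposition 1, and $S$ is closed throughout. A geodesic loop of length $2a$ at a point $x$ is freely homotopic to a power of a primitive closed geodesic $\gamma$ with $\ell_\gamma\le 2a$. The displacement formula for a hyperbolic isometry gives
\begin{equation}\label{loop}
\ell_\gamma\cosh d(x,\gamma)\le2\sinh a .
\end{equation}
In particular the injectivity radius is at least $\sinh^{-1}(1/2)$ on $S'$.

\subsection{A holomorphic quadratic differential}
A {\it form of weight} $j\in\mathbb Z$ is a section $v\,(dz/y)^j$ of the $j$-th power of the canonical bundle. Its pointwise norm is $|v|$. Weights add under multiplication and change sign under conjugation. The Maass operators (see \cite{F})
$$\Ra=2iy\,\partial_z+j,\qquad \Lo=-2iy\,\partial_{\bar z}-j$$
raise and lower the weight by one. They are invariant under $\mathrm{PSL}(2,\mathbb R)$ and obey the Leibniz rule. Moreover $\overline{\Ra v}=\Lo\bar v$ and $\Ra^*=-\Lo$, and the kernel of $\Lo$ consists of the holomorphic forms. For real functions, $\nabla a\cdot\nabla b=\re(\Ra a\,\Lo b)$. The Casimir operator
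$$\Omega=-\Lo\Ra-j(j+1)=-\Ra\Lo-j(j-1)$$
commutes with $\Ra$ and $\Lo$, and equals $-\Delta$ on functions. Put $\Omega_0=\Omega-\frac14$.

For $0<\epsilon\le\frac14$, let $\mathcal V_\epsilon$ be the sum of the eigenspaces of $\Omega$ in weight $1$ with eigenvalue at most $\frac14+\epsilon$. It is spanned over $\mathbb C$ by the holomorphic $1$-forms, which have eigenvalue $0$, and by the forms $\Ra f$, where $f$ is an eigenfunction with eigenvalue in $(0,\frac14+\epsilon]$.

The {\it tower} of $u\in\mathcal V_{1/4}$ is the sequence of forms $v_j$ of weight $j$ given by $v_1=u$ and
$$v_{j-1}=(\tfrac12-j)^{-1}\Lo v_j\quad(j\le1),\qquad v_{j+1}=(j+\tfrac12)\,\Ra\,(\Omega+j(j+1))^{-1}v_j\quad(j\ge1).$$
With $h_j=\Omega_0v_j$ we have, for all $j\in\mathbb Z$,
\begin{equation}\label{tower}
\Lo v_j=(\tfrac12-j)v_{j-1},\qquad \Ra v_j=(j+\tfrac12)v_{j+1}+\frac{h_{j+1}}{j+\frac12}.
\end{equation}
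Let $w_j=2/(4j^2-1)$, so that $\sum_{j\ge1}w_j=1$, and define
$$Q(u)=v_1^2-\sum_{j\ge1}w_jv_{1+j}v_{1-j},\qquad \rho=|u|^2,\qquad \tau=\sum_{j\ge1}w_j\frac{|v_{1+j}|^2+|v_{1-j}|^2}{2}.$$
The first series is modelled on the lowest weight vectors in a tensor product of two representations of $\mathrm{SL}(2,\mathbb R)$; compare \cite{Re}.

\begin{lemma}\label{Q}
We have $\|v_j\|\le C\|u\|$ and $\|h_j\|\le C\|h_1\|$ for all $j$. The series $Q(u)$ converges in $L^1$ to a holomorphic quadratic differential. Furthermore
$$\int_S(\tau-\rho)=\langle\mathfrak a(\Omega_0)u,u\rangle,$$
where $\mathfrak a(\xi)/\xi$ is a fixed smooth function which is at least $\frac43$ on $[-\frac14,\frac14]$.
\end{lemma}
\textbf{Proof.} Suppose that $\Omega_0u=\xi u$. Then $\|\Lo v_j\|^2=((j-\frac12)^2+\xi)\|v_j\|^2$. Hence $\|v_{1+j}\|^2=A_j\|u\|^2$ and $\|v_{1-j}\|^2=A_j'\|u\|^2$, where
$$A_j=\prod_{i=1}^{j}\Big(1+\frac{\xi}{(i+\frac12)^2}\Big)^{-1},\qquad A'_j=\prod_{i=0}^{j-1}\Big(1+\frac{\xi}{(i-\frac12)^2}\Big).$$
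These products are holomorphic and uniformly bounded for complex $|\xi|<1$. Different eigenspaces stay orthogonal in each weight, and $(h_j)$ is the tower of $h_1$. This gives the norm bounds, and the last formula with $\mathfrak a=\frac12\sum w_j(A_j+A_j')-1$.

Now $\sum_{i\ge1}(i+\frac12)^{-2}<1$. For $-\frac14\le\xi\le0$ we get $A_j\le(1-|\xi|)^{-1}\le1+\frac43|\xi|$ and $A'_j\le1-4|\xi|$. For $\xi\ge0$ we get $A_j\ge1-\xi$ and $A_j'\ge1+4\xi$. So $\mathfrak a(0)=0$ and $\mathfrak a(\xi)/\xi\ge\frac43$.

Finally put $t_j=v_{1+j}v_{-j}$. By (\ref{tower}),
$$\Lo(v_1^2)=-t_0,\qquad -w_j\Lo(v_{1+j}v_{1-j})=\frac{t_{j-1}}{2j-1}-\frac{t_j}{2j+1}.$$
So $\Lo$ maps the $j$-th partial sum of $Q(u)$ to $-t_j/(2j+1)$, which tends to $0$ in $L^1$. By Weyl's lemma $Q(u)$ is holomorphic. $\Box$

\medskip
At each point choose $\mathbf e$ of weight $2$ and norm $1$ with $v_1=\mathbf e\,\bar v_1$. Then
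\begin{equation}\label{square}
\frac12\sum_{j\ge1}w_j|v_{1+j}-\mathbf e\,\bar v_{1-j}|^2=\tau-\rho+\re(\bar{\mathbf e}\,Q(u))\le\tau-\rho+|Q(u)|.
\end{equation}

\begin{remark}
If $u\ne0$ has its spectrum in $[0,\frac14)$, then (\ref{square}) and Lemma \ref{Q} show that $Q(u)\neq0$. The space of holomorphic quadratic differentials has dimension $3g-3$. So the number $N$ of eigenvalues in $[0,\frac14)$ satisfies $g+N-1\le3g-3$. This reproves $\lambda_{2g-2}\ge\frac14$.
\end{remark}

We call {\it defect} of $u$ the non-negative function
$$\sigma=\tau-\rho+|Q(u)|+\sum_{j\in\mathbb Z}\frac{|h_j|^2}{1+j^2},$$
and we put $\Sigma=\int_S\sigma$. Let $\mathfrak b(\xi)=\mathfrak a(\xi)+\xi^2$, so that $\mathfrak b(\xi)/\xi\ge1$ on $[-\frac14,\frac14]$. Lemma \ref{Q} and (\ref{square}) give
\begin{equation}\label{budget}
\Sigma\le C\big(\langle\mathfrak b(\Omega_0)u,u\rangle+\|Q(u)\|_1\big)
\end{equation}
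and, almost everywhere,
\begin{equation}\label{pointwise}
|v_2-\mathbf e\,\bar v_0|^2\le3\sigma,\qquad |Q(u)|+\sum_{j\in\mathbb Z}\frac{|v_j|^2+|h_j|^2}{1+j^2}\le C(\rho+\sigma).
\end{equation}

\subsection{Forms with small defect}
Put $\beta=\sqrt{\rho\sigma}+\sigma$, $\alpha=v_1\bar v_0$ and $\zeta=v_2\bar v_1-\alpha=(v_2-\mathbf e\,\bar v_0)\bar v_1$. By (\ref{pointwise}),
\begin{equation}\label{zeta}
\zeta=O(\beta),\qquad |v_2|^2-|v_0|^2=O(\beta).
\end{equation}
By (\ref{tower}), up to errors $O(\beta)$ we have $\Ra\rho=\frac32v_2\bar v_1-\frac12\alpha$ and $\Lo(v_2\bar v_1)=\frac32(|v_2|^2-\rho)$. Computing $\Lo\alpha$ in the same way, we find
\begin{equation}\label{identities}
\begin{gathered}
\Ra\rho=\alpha+O(\beta),\qquad \Lo\alpha=\tfrac12(\rho-|v_0|^2)+O(\beta),\\
\Lo\zeta=-2(\rho-|v_0|^2)+O(\beta).
\end{gathered}
\end{equation}
Let $\varphi$ be a real Lipschitz function on $S$, or one with compact support on $\mathbb H$. Integrating by parts, first in the third identity and then in the other two, we obtain
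\begin{equation}\label{weak}
\Big|\int\varphi\,(\rho-|v_0|^2)\Big|+\Big|\int\nabla\rho\cdot\nabla\varphi\Big|\le C\int(|\varphi|+|\nabla\varphi|)\,\beta .
\end{equation}
Thus $\rho$ is almost harmonic. We also have
\begin{equation}\label{gradient}
|\nabla\rho|\le C(\rho+\sigma).
\end{equation}

Lift the tower to $\mathbb H$ and define
$$\hat\rho(x)=\int_{B(x,1)}\rho,\qquad \sigma_r(x)=\int_{B(x,r)}\sigma,\qquad \mu_x=\int_{B(x,1)}v_0 .$$
The integrals are taken in $\mathbb H$, and the resulting functions descend to $S$. Note that $\mu_x$ is a linear form in $u$.

Let $I(r)=\int_{B(x,r)}\rho$. In polar coordinates about $x$, the field $\tanh(t/2)\partial_t$ has divergence $1$. The divergence theorem and (\ref{gradient}) give $I'(r)\le C(I(r)+\sigma_r(x))$ for $r\ge1$. Hence
\begin{equation}\label{harnack}
\int_{B(x,r)}\rho\le e^{Cr}(\hat\rho(x)+\sigma_r(x)).
\end{equation}

We shall take limits of lifted towers coming from varying surfaces. If $\rho+\sigma$ is bounded in $L^1_{loc}(\mathbb H)$ along a sequence, then each $v_j$ is bounded in $H^1_{loc}$, by (\ref{tower}) and (\ref{pointwise}). So along a subsequence every $v_j$ converges in $L^2_{loc}$, and $\hat\rho$ and $\mu$ converge locally uniformly.

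\begin{lemma}\label{wave}
There is an absolute constant $T\ge1$ such that the following hold at every $x\in\mathbb H$ with $\hat\rho(x)>T\sigma_T(x)$.
\begin{itemize}
\item[(a)] $\hat\rho(x)\le T|\mu_y|^2$ whenever $d(x,y)\le3$.
\item[(b)] There is $x'$ with $d(x,x')=1$ and $\hat\rho(x')\ge e^{3/4}\hat\rho(x)$.
\item[(c)] There is $x''$ with $d(x,x'')=2$ such that $|\mu_y|>|\mu_x|$ whenever $d(x'',y)\le1$.
\end{itemize}
Moreover, for every $a>0$ there is $T_a$ such that $\hat\rho\le T_a\sigma_{T_a}$ at all points within distance $3$ of a closed geodesic of length at most $a$.
\end{lemma}
\textbf{Proof.} Consider a sequence of towers such that, at a fixed point $x$, the $n$-th one has $\hat\rho(x)=1$ and $\sigma_n(x)<1/n$. By (\ref{harnack}) we may pass to a limit. It is smooth, since $\Omega_0v_j=0$. As $\beta\to0$ in $L^1_{loc}$, relations (\ref{tower}), (\ref{zeta}) and (\ref{identities}) give in the limit
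$$|v_0|^2=\rho,\qquad \Ra\rho=\alpha,\qquad \Lo\alpha=0,\qquad \Ra v_0=\tfrac12v_1 .$$
So $\rho$ is harmonic, hence positive, and $|\nabla\rho|=\rho$. The function $\log\rho$ has unit gradient and Laplacian $-1$. Its gradient lines are therefore geodesics, and its level curves are horocycles. In suitable half-plane coordinates $\rho$ is thus a multiple of $\operatorname{Im}z$. Also $\bar v_0\Ra v_0=\frac12\alpha=v_0\Ra\bar v_0$, so $v_0$ has constant argument.

It follows that in the limit $\hat\rho$ and $\mu$ are non-zero multiples of $\operatorname{Im}z$ and $(\operatorname{Im}z)^{1/2}$ respectively. Taking $x'$ and $x''$ vertically above $x$, we see that (a), (b) and (c) hold with $T=n$ for all large $n$ in the subsequence. This proves the first statement by contradiction.

If the last statement failed, we would get such a sequence in which each $\rho$ is invariant under a hyperbolic isometry with axis within distance $3$ of $x$. After taking a power, its translation length lies in $[1,a+1]$. A limit of these isometries would be hyperbolic and would preserve $\operatorname{Im}z$, which is impossible. $\Box$

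\medskip
Start at any $x\in\mathbb H$ and apply (b) as long as possible, but at most $i$ times. This gives, for every integer $i\ge0$,
\begin{equation}\label{growth}
\hat\rho(x)\le e^{-3i/4}\sup_{d(x,y)\le i}\hat\rho(y)+T\sup_{d(x,y)\le i}e^{-3d(x,y)/4}\sigma_T(y).
\end{equation}

\subsection{Large embedded discs}
Here we use the unit disc model $\mathbb D$. The discs $B_r$ are centered at $0$, and $(t,\vartheta)$ are polar coordinates. Recall that a solution of $\Delta f+\frac14f=0$ on $\mathbb D$ with angular frequency $l$ is a multiple of $\Phi_l(t)e^{il\vartheta}$, where
\begin{equation}\label{legendre}
\Phi_l(t)=\frac1{2\pi}\int_0^{2\pi}\frac{\cos l\vartheta\ d\vartheta}{(\cosh t-\sinh t\cos\vartheta)^{1/2}}\ \sim\ \frac2\pi\,te^{-t/2}\qquad(t\to\infty).
\end{equation}

Let $W_0$ be the span of $z\,dz^2$, $z^3dz^2$ and $z^5dz^2$. These differentials are integrable on $\mathbb D$. A non-zero element of $W_0$ vanishes to odd order at $0$, so it is not the square of a holomorphic $1$-form.

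\begin{lemma}\label{disc}
For every $\eta>0$ there is $R_0\ge3$ such that every tower lifted to $\mathbb D$ and every $q\in W_0$ satisfy
$$\|q\|_1\le\eta\Big(\sup_{B_{R_0}}\hat\rho+\int_{B_{R_0}}\sigma+R_0\int_{B_{R_0}}\big(|h_0|^2+|Q(u)-q|\big)\Big).$$
\end{lemma}
\textbf{Proof.} Otherwise there is a sequence with $R_0\to\infty$ for which, after scaling, the bracket is at most $1$ and $\|q\|_1>\eta$. Along it $\rho+\sigma$ is bounded in $L^1_{loc}$. By (\ref{pointwise}) so is $Q(u)$, and hence so is $q$. Pass to a subsequence along which the $v_j$ converge in $L^2_{loc}$, the forms $Q(u)$ converge in $L^1_{loc}$ to a non-zero $q\in W_0$, and the defects converge weakly to a measure $\sigma_\infty$ of mass at most $1$. In the limit $\hat\rho\le1$ and $\Delta v_0+\frac14v_0=0$.

\smallskip
{\it The limit $v_0$ is zero.} In this paragraph $\rho$ denotes the limit. By (\ref{growth}) we have $\hat\rho(x)\le e^{-3i/4}+T\sigma_\infty(\bar B(x,i+T))$ for all $i$. So $\hat\rho$ tends to $0$ at infinity, and the mean of $\rho$ over $B_{r'}$ tends to $0$ as $r'\to\infty$. For $r\ge1$ put
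$$I(r)=\int_{B_r}\rho,\qquad J(r)=\int_{\mathbb D}\min(1,e^{r-t})^2\rho=\int_0^\infty2e^{-2a}I(r+a)\,da .$$
Here $J(r)$ is finite because $\hat\rho\le1$. For $r'>r$, let $\varphi$ be the radial $C^1$ function supported in $\bar B_{r'}$ with
$$-\Delta\varphi=1_{B_r}-\frac{|B_r|}{|B_{r'}|}1_{B_{r'}} .$$
Then $0\le-\varphi'(t)\le|B_{\min(t,r)}|/(2\pi\sinh t)\le\min(1,e^{r-t})$, so $\varphi+|\nabla\varphi|\le(r+2)\min(1,e^{r-t})$. Apply (\ref{weak}) and the Cauchy--Schwarz inequality along the sequence, pass to the limit, and then let $r'\to\infty$. We get
$$I(r)\le Cr\,(J(r)^{1/2}+1).$$
Insert this in the formula for $J$ and use $J(r+a)\le e^{2a}J(r)$. The result is $J(r)\le Cr(J(r)^{1/2}+1)$, so $I(r)\le J(r)\le Cr^2$. By (\ref{pointwise}), $\int_{B_r}|v_0|^2\le Cr^2$. On the other hand, by (\ref{legendre}), a non-zero angular Fourier component of $v_0$ would make this integral grow at least like $r^3$. Thus $v_0=0$. By (\ref{tower}), in the limit $v_1$ is holomorphic and $v_j=0$ for all $j\le0$.

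\smallskip
{\it The limits satisfy $q=v_1^2$.} We must control the tail of the series $Q(u)$. Fix $q_*=z^ldz^2$ with $l\ge0$. Let $\chi$ be the radial function which is $1$ on $B_r$, is $0$ outside $B_{r+1}$, and is affine in $t$ in between. For a member of the sequence put $b_j=\int\chi\,\bar q_*v_{1+j}v_{1-j}$. For each fixed $j\ge1$, $b_j$ tends to $0$ along the sequence.

We have $\Ra\bar q_*=0$ and $\int\Ra(\chi\,\bar q_*v_jv_{1-j})=0$. So (\ref{tower}) gives, for $j\ge1$,
$$|(j+\tfrac12)b_j-(j-\tfrac32)b_{j-1}|\le\varepsilon_j,$$
where
$$\varepsilon_j=C\int|q_*|\Big(|\nabla\chi|\,|v_jv_{1-j}|+\frac\chi j\big(|h_{j+1}v_{1-j}|+|v_jh_{2-j}|\big)\Big).$$
Multiplying by $j-\frac12$, we see that $(j^2-\frac14)b_j$ changes by at most $j\varepsilon_j$ between the indices $j-1$ and $j$. With (\ref{pointwise}) this yields, for any $j_0\ge1$,
$$\sum_{j>j_0}w_j|b_j|\le C|b_{j_0}|+C\sum_{j>j_0}\frac{\varepsilon_j}{j^2}\le C|b_{j_0}|+C\int|q_*|\Big(|\nabla\chi|+\frac\chi{j_0}\Big)(\rho+\sigma).$$
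Now $|q_*|\le Ce^{-2t}$, and $\int_{B_{r+1}}(\rho+\sigma)\le Ce^r$ far along the sequence. Pass to the limit along the sequence, and then let $j_0\to\infty$. We obtain
$$\Big|\int\chi\,\bar q_*(q-v_1^2)\Big|\le Ce^{-r}.$$
The integral equals $\int\chi|q_*|^2$ times the $l$-th Taylor coefficient of $q-v_1^2$. Letting $r\to\infty$ shows that all these coefficients vanish. So $q$ is a square, a contradiction. $\Box$

\begin{lemma}\label{spread}
For every $R_0$ there are $R_1\ge R_0$ and $\epsilon\in(0,\frac14]$ with the following property. Suppose that the discs $B(p,R_1)$, $p\in P$, are embedded in $S$ and disjoint. If $h$ is a combination of eigenfunctions with eigenvalues at most $\frac14+\epsilon$, then
$$R_0\sum_{p\in P}\int_{B(p,R_0)}|h|^2\le\|h\|^2.$$
\end{lemma}
\textbf{Proof.} Integration over discs of radius $r\ge1$ in $\mathbb H$ multiplies a $\lambda$-eigenfunction by the integral over $B_r$ of the spherical function of eigenvalue $\lambda$. For $\lambda\le\frac14$ this spherical function is at least $\Phi_0$. By (\ref{legendre}) and continuity in $\lambda$, the multiplier is at least $re^{r/2}/C$ on $[0,\frac14+\epsilon]$, for some $\epsilon=\epsilon(r)>0$.

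Hence $h(x)=\int_{B(x,r)}h'$ for a function $h'$ with $\|h'\|\le Cr^{-1}e^{-r/2}\|h\|$, and $|h(x)|^2\le Ce^r\int_{B(x,r)}|h'|^2$. With $R_1=R_0+r$, the left side of the asserted inequality is at most $CR_0|B_{R_0}|r^{-2}\|h\|^2$. Now take $r$ large. $\Box$

\subsection{Proof of Proposition 1}
We need a version for algebraic cones of Milman's lemma on flat vectors in linear subspaces \cite{Mi}.

\begin{lemma}\label{flat}
Let $Y\subset\mathbb C^d$ be the common zero set of $n$ homogeneous polynomials of positive degree, and let $d>n+k$. Given finitely many linear forms $\mu_i$, at least $k$ in number, there is a non-zero $u\in Y$ for which $\max_i|\mu_i(u)|$ is attained at $k$ or more indices.
\end{lemma}
\textbf{Proof.} We have $Y\ne\{0\}$, and we may assume that the $\mu_i$ have no common zero on $Y\setminus\{0\}$. Then $\{u\in Y:\max|\mu_i(u)|\le1\}$ is bounded. Choose $u$ in this set so that $A=\{i:|\mu_i(u)|=1\}$ is as large as possible. Then $A\neq\emptyset$, so $u\ne0$.

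Suppose that $A$ has fewer than $k$ elements. An irreducible component through $u$ of $\{u'\in Y:\mu_i(u')=\mu_i(u)\text{ for }i\in A\}$ has positive dimension, so it is connected and unbounded. The function $\max_{i\notin A}|\mu_i|$ is less than $1$ at $u$, so it takes the value $1$ somewhere on this component. This contradicts the choice of $u$. $\Box$

\medskip
We choose constants in the following order, independently of $S$.
\begin{enumerate}
\item A small $\eta\in(0,1)$, and then $R_0$ from Lemma \ref{disc}.
\item $R_1$ and $\epsilon$ from Lemma \ref{spread}.
\item $R\ge R_1$ such that $\int_{\mathbb D\setminus B_R}|q|\le\|q\|_1/(3R_0)$ for all $q\in W_0$.
\item A large $D\ge4R$.
\item A small $c\in(0,\epsilon/2)$.
\end{enumerate}
The remaining conditions on $\eta$, $D$ and $c$ appear in Steps 6 and 7.

\subsubsection*{Step 1. Marked points.}
Let $\delta$ be the distance to $\mathcal T$, and let $\mathcal G$ be the union of the closed geodesics of length at most $2R$. The distance to an empty set is $+\infty$. Put
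$$U=\{x\in S:\ \delta(x)\ge D,\ d(x,\mathcal G)\ge D\}.$$
By (\ref{loop}), a point of injectivity radius at most $R$ lies within distance $R+1$ of $\mathcal G\cup\mathcal T$. So the injectivity radius exceeds $R$ on $U$. It is $1$-Lipschitz and at most $R$ on $\mathcal G\cup\mathcal T$, so $U\supset S_{D+R}$.

Let $P$ be a maximal $D$-separated subset of $U$, and let $k$ be its cardinality. The discs $B(p,R)$, $p\in P$, are embedded and disjoint, and $k\ge|S_{D+R}|/|B_D|$. It therefore suffices to prove that
\begin{equation}\label{goal}
-\Delta-\tfrac14-c\,1_{S'}\ \text{ has at most $2g-2-k$ negative eigenvalues.}
\end{equation}

For $p\in P$ fix a holomorphic universal covering $\pi_p:\mathbb D\to S$ with $\pi_p(0)=p$. For $\mathbf q=(q_p)\in W_0^P$, let $\Theta\mathbf q$ be the sum of the push-forwards (Poincar\'e series) of the $q_p$ under the $\pi_p$. Put $|\mathbf q|=\sum\|q_p\|_1$. Then $\Theta\mathbf q$ is a holomorphic quadratic differential on $S$. By the choice of $R$,
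\begin{equation}\label{theta}
\|\Theta\mathbf q\|_1\le|\mathbf q|,\qquad \sum_{p\in P}\int_{B_R}|\pi_p^*\Theta\mathbf q-q_p|\le\frac{|\mathbf q|}{3R_0}.
\end{equation}
In particular $\Theta$ is injective, and its image $W$ has dimension $3k$.

\subsubsection*{Step 2. Choice of the form $u$.}
Suppose that (\ref{goal}) fails. Then there is a complex space $\mathcal F$ of functions of mean zero, of dimension $2g-2-k$, on which $E(f)\le c\int_{S'}|f|^2$. Write $f=f'+f''$, where $f'$ is the spectral projection of $f$ to $[0,\frac14+\epsilon]$. Since $E(f'')\ge\epsilon\|f''\|^2$,
$$E(f')\le2c\int_{S'}|f'|^2-(\epsilon-2c)\|f''\|^2 .$$
In particular $f\mapsto f'$ is injective on $\mathcal F$.

The function $\psi(\xi)=(\xi/\mathfrak b(\xi))^{1/2}$ is smooth and positive on $[-\frac14,\frac14]$. The forms
$$u=\omega+\Ra\,\Omega^{-1/2}\psi(\Omega_0)f',\qquad \omega\text{ a holomorphic $1$-form},\quad f\in\mathcal F,$$
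make up a subspace $V\subset\mathcal V_\epsilon$ of dimension $3g-2-k$. They satisfy
$$\langle\mathfrak b(\Omega_0)u,u\rangle=\mathfrak b(-\tfrac14)\|\omega\|^2+E(f')\le2c\int_{S'}|f'|^2 .$$
Moreover $v_0=-(1+4\Omega_0)^{1/2}\psi(\Omega_0)f'$, so
$$\|v_0+\psi(0)f'\|\le C\|\Omega_0\psi(\Omega_0)f'\|\le C\|h_1\|.$$
Put $m=\int_{S'}\rho$. By (\ref{budget}) and (\ref{pointwise}), every $u\in V$ therefore satisfies
\begin{equation}\label{budget2}
\Sigma\le Cc\,(m+\Sigma)+C\|Q(u)\|_1 .
\end{equation}

Let $X\supset P$ be a maximal $1$-separated subset of $\{\delta\ge1\}$. The conditions
$$Q(u)\in W,\qquad \mu_p=0\ \text{ for all }p\in P$$
amount to $(3g-3-3k)+k$ homogeneous equations on $V$. By Lemma \ref{flat} they have a solution $u\ne0$ for which
$$M=\max_{x\in X}|\mu_x|^2$$
is attained at $k$ or more points of $X$. (If $X$ is empty, put $M=0$.) We fix this $u$ and write $Q(u)=\Theta\mathbf q$. We shall contradict (\ref{budget2}).

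\subsubsection*{Step 3. The mass near $\mathcal G\cup P$.}
The set $\mathcal G\cup P$ is not empty. Let $d$ be the distance to it. By Lemma \ref{wave} and the equations $\mu_p=0$, we have $\hat\rho\le C_R\sigma_{C_R}$ on $\{d\le3\}$. Integrating this gives $\int_{d\le2}\rho\le C_R\Sigma$.

Locally, $d$ is a minimum of finitely many distance functions to points and complete geodesics of $\mathbb H$. So $\Delta d\le\coth d$ on $\{d>0\}$, in the sense of distributions. Let $G$ be a fixed smooth non-increasing function, constant on $[0,1]$ and equal to $e^{-4t/3}$ for $t\ge2$. Since $\frac{16}9-\frac43\coth2>\frac13$, we get
$$\Delta (G(d))\ge\tfrac13G(d)-C\,1_{\{d\le2\}}.$$
Now (\ref{weak}) with $\varphi=G(d)$ gives $\int G(d)\rho\le C_R\Sigma+C(\Sigma\int G(d)\rho)^{1/2}$. Hence
\begin{equation}\label{obstacle}
\int_Se^{-4d/3}\rho\le C_R\Sigma .
\end{equation}
In particular $\Sigma>0$. From now on we scale $u$ so that $\Sigma=1$.

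\subsubsection*{Step 4. The boundary of the thin part.}
The set $Z=\{0<\delta<\frac12\}$ lies in the collars. There $\delta$ is smooth, its level curves are circles of length less than $2$, and $\Delta\delta=\kappa$, where $\kappa=\tanh|t|$. Let $\varphi\ge0$ be a function of $\delta$, supported in $Z$, with $\varphi+|\nabla\varphi|\le C$. We claim that
\begin{equation}\label{radial}
\int\varphi\,(\rho+\partial_\delta\rho)\le C\int_Z\beta+C_R .
\end{equation}

Write $\approx$ for equality up to $O(\int_Z(\beta+(1-\kappa)\rho))$. Since $1-\kappa\le4e^{-2|t|}\le4e^{-4d/3}$, such errors are acceptable by (\ref{obstacle}). The form $\nu=-\Ra\delta$ has weight $1$ and norm $1$, and $\Lo\nu=-\kappa$. Hence $\Ra\bar\nu=-\kappa$ and $\Lo\bar\nu=\kappa\bar\nu^2$. Consider the functions $f_j=v_j\bar\nu^j$, and put
$$\mathcal I=\int\varphi\,(\rho-\re f_1\bar f_0).$$
Since $\partial_\delta\rho=-\re(\bar\nu\Ra\rho)$, the left side of (\ref{radial}) is $\approx\mathcal I$ by (\ref{identities}). By (\ref{zeta}) and (\ref{weak}),
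$$\int\varphi\,|f_1-f_0|^2\approx2\mathcal I\approx\int\varphi\,|f_1-f_2|^2 .$$

On functions, $\mathcal D=\nu\Lo-\bar\nu\Ra$ is $\pm2i$ times the arclength derivative along the level circles. By (\ref{tower}),
$$\mathcal Df_1=2\kappa f_1-\tfrac12f_0-\tfrac32f_2+O(\sqrt\sigma).$$
Therefore $\re\int\varphi\,\bar f_1\mathcal Df_1\approx2\mathcal I$, while
\begin{align*}
\int\varphi\,|\mathcal Df_1|^2&\approx\int\varphi\,|\tfrac12(f_1-f_0)+\tfrac32(f_1-f_2)|^2\\
&\le\int\varphi\,\big(|f_1-f_0|^2+3|f_1-f_2|^2\big)\approx8\mathcal I .
\end{align*}
On each circle $\mathcal D$ is self-adjoint, and its non-zero eigenvalues have modulus at least $2\pi$. So $2\mathcal I\le8\mathcal I/(2\pi)$ up to an acceptable error. As $4/\pi<2$, this proves (\ref{radial}).

\subsubsection*{Step 5. The mass of the thick part.}
Put $F=\int_{S'}e^{-2\delta}\rho$. We show that
\begin{equation}\label{mass}
m\le C_Re^{4D/3},\qquad F\le C_Re^{2D/3}.
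\end{equation}
By the maximality of $P$, we have $d\le D$ on $\{\delta\ge D\}$. So (\ref{obstacle}) gives
\begin{equation}\label{far}
\int_{\delta\ge D}\rho\le C_Re^{4D/3}.
\end{equation}
If $\mathcal T$ is empty, this proves (\ref{mass}). Assume that it is not.

Fix a smooth non-decreasing function $\theta$ which goes from $0$ to $1$, with $\theta'$ supported in $(0,\frac12)$. Let $G\ge0$ be non-increasing with Lipschitz derivative, and suppose that $G+|G'|\le Ce^{-at}$ for some $a\in[0,2]$. Below, all these functions are evaluated at $\delta$. As in Step 3, $\Delta\delta\le1$ on $\{\delta>0\}$, because the distance to a geodesic of $\mathbb H$ has Laplacian at most $1$ off that geodesic. Hence $\Delta(G(\delta))\ge G''+G'$, and
\begin{align*}
\int\nabla\rho\cdot\nabla(\theta G)&=\int\nabla(\theta\rho)\cdot\nabla G+\int\theta'(G\,\partial_\delta\rho-G'\rho)\\
&\le-\int\rho\,\big(\theta(G+G')\big)'+\int\theta'G\,(\rho+\partial_\delta\rho).
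\end{align*}
By (\ref{weak}), (\ref{radial}) and the Cauchy--Schwarz inequality, we conclude that
\begin{equation}\label{test}
\int\rho\,\big(\theta(G+G')\big)'\le C\Big(\int_{S'}e^{-2a\delta}\rho\Big)^{1/2}+C_R .
\end{equation}

Let $F_0=\int\theta'\rho$, so that $F_0\le CF$. Gronwall's lemma applied to (\ref{gradient}) along the normal segments gives $\int_Z\rho\le C(F_0+1)$. We now use (\ref{test}) three times.
\begin{itemize}
\item With $G=1$ and $a=0$ we get $F_0\le C\sqrt m+C_R$.
\item With $G=e^{-2t}$ and $a=2$ we get $2\int\theta e^{-2\delta}\rho\le F_0+C\sqrt F+C_R$. Hence $F\le CF_0+C_R\le C\sqrt m+C_R$.
\item Take $a=1$, with $G=e^{-t}-e^{-D}(1+D-t)$ for $t\le D$ and $G=0$ for $t\ge D$. Then $G+G'=-e^{-D}(D-t)$ for $t\le D$, and we get
$$\int_{0<\delta<D}\rho\le CDF+e^D(C\sqrt F+C_R).$$
\end{itemize}
Together with (\ref{far}), these inequalities give
$$m\le C_R\big(D\,m^{1/2}+e^Dm^{1/4}+e^{4D/3}\big).$$
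The bound on $m$ in (\ref{mass}) follows, and with it the bound on $F$.

\subsubsection*{Step 6. The size of $u$ near the marked points.}
The injectivity radius is bounded below on $S'$. So the discs of radius $T$ about the lifts of the points of $X$ have bounded overlap in $\mathbb H$. Therefore
$$\sum_{x\in X}\sigma_T(x)\le C,\qquad \sum_{x\in X,\ \delta(x)<3}\hat\rho(x)\le CF .$$
Suppose that $x\in X$ satisfies $|\mu_x|^2=M$ and $\delta(x)\ge3$. Then $\hat\rho(x)\le T\sigma_T(x)$. Indeed, otherwise Lemma \ref{wave}(c) gives a point $x''$ with $\delta(x'')\ge1$, and a point $y\in X$ within distance $1$ of $x''$ has $|\mu_y|^2>M$.

For every $x$ we have $|\mu_x|^2\le C(\hat\rho(x)+\sigma_1(x))$. Summing over $k$ points at which $M$ is attained, we obtain
\begin{equation}\label{top}
kM\le C(F+1)\le C_Re^{2D/3}.
\end{equation}

By Lemma \ref{wave}(a), $\hat\rho\le T(M+\sigma_T)$ on $\{\delta\ge1\}$. For $p\in P$ put $a_p=\sup_{B(p,R)}\hat\rho$, and apply (\ref{growth}) with $i=\lfloor D-R-1\rfloor$. All points $y$ that occur satisfy $d(p,y)\le D-1$, so $\delta(y)\ge1$. In particular $B(y,T)$ projects to $S$ with bounded multiplicity. We get
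$$a_p\le C_Re^{-3D/4}M+C\int_{d(p,w)\le D+T}\min\big(1,\,C_Re^{-3d(p,w)/4}\big)\,\sigma(w)\,dw,$$
where the integral and the distances are taken on $S$.

Fix $w\in S$. At most one $p\in P$ has $d(p,w)<D/2$. The number of $p\in P$ with $D/2\le d(p,w)\le t$ is at most $Ce^{t-D/2}$. To see this, lift these points to $\mathbb H$ as close as possible to a lift of $w$, and move each one a distance $D/2-1$ towards that lift. This produces a $2$-separated set in a disc of radius $t-D/2+1$.

So the sum over $p$ of the weights in the above integrals is at most $1+C_Re^{-D/4}$. Together with (\ref{top}), this gives $\sum a_p\le C+C_Re^{-D/12}$. We choose $D$ so large that
\begin{equation}\label{sup}
\sum_{p\in P}a_p\le C,
\end{equation}
with an absolute constant $C$.

\subsubsection*{Step 7. Conclusion.}
Apply Lemma \ref{disc} to $q_p$ and to the lift of the tower under $\pi_p$, and sum over $p\in P$. The four terms in the bracket are controlled, in order, by (\ref{sup}), by $\Sigma=1$, by Lemma \ref{spread} together with $\|h_0\|^2\le\Sigma$, and by (\ref{theta}). We find
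$$|\mathbf q|\le\eta\,(C+1+1+|\mathbf q|/3).$$
Hence $\|Q(u)\|_1\le|\mathbf q|\le C\eta$. Now (\ref{budget2}) and (\ref{mass}) give
$$1=\Sigma\le C_R\,c\,e^{4D/3}+C\eta .$$
The last constant $C$ is absolute, so $\eta$ can be fixed at the outset with $C\eta<\frac12$. The constant $c$ is chosen last, and we take it so small that the first term is less than $\frac12$. This contradiction proves (\ref{goal}), and hence Proposition 1. $\Box$

\section{Short geodesics and the spectrum above $1/4$}
In this section functions are real valued. Define $t_\gamma$ by $\ell_\gamma\cosh t_\gamma=1$, so that $t_\gamma\le\log(2/\ell_\gamma)$. Each component of $\mathcal T$ consists of two {\it half-cylinders} $\{0\le t<t_\gamma\}$.

On a half-cylinder write $f=f_0(t)+f_\perp$, where $f_0$ is the mean of $f$ over the level circles. Put $\phi=(\ell_\gamma\cosh t)^{1/2}f_0$ and $b=\phi(t_\gamma)=f_0(t_\gamma)$. The decomposition is orthogonal for both $E$ and the $L^2$ norm. The part $f_0$ contributes $\int\phi^2dt$ to $\|f\|^2$, and its contribution to $E(f)$ is
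\begin{equation}\label{liouville}
\mathcal E(\phi)-\tfrac12b^2\tanh t_\gamma,\qquad\text{where }\ \mathcal E(\phi)=\int_0^{t_\gamma}\Big(\phi'^2+\frac{\phi^2}{4\cosh^2t}\Big)dt .
\end{equation}
We shall use twice that $\int_0^\infty t^2/(4\cosh^2t)\,dt<1$.

\subsection{Proof of Theorem 2}
\subsubsection*{The upper bound.}
Put $\mathcal N(f)=\int_{S'}f^2+\int_{\mathcal T}f_\perp^2$. Then $\|f\|^2=\mathcal N(f)+\sum\int\phi^2$, where the sum runs over the half-cylinders.

On $\mathcal T$ we have $\int|\nabla f_\perp|^2\ge4\pi^2\int f_\perp^2$. The one-dimensional trace inequality on the components of $Z$ gives $\frac32\sum b^2\le\int_Z|\nabla f|^2+C\int_Zf^2$. So every $f\in H^1(S)$ satisfies
$$E(f)+C\int_{S'}f^2\ge\mathcal N(f)+\sum(\mathcal E(\phi)+b^2).$$
Let $\mathcal H$ be the subspace given by Proposition 1. For an absolute $c_1\in(0,1)$ we get
\begin{equation}\label{coercive}
E(f)\ge c_1\Big(\mathcal N(f)+\sum(\mathcal E(\phi)+b^2)\Big)\qquad(f\in\mathcal H).
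\end{equation}

For the sharp constant we need $\mathcal E(\phi)$ with coefficient $1$. Call a half-cylinder {\it long} if $t_\gamma\ge4/c_1$. Given $f\in H^1(S)$, let $\tilde f\in H^1(S)$ be obtained by replacing $\phi$ with $\tilde\phi=bt/t_\gamma$ on every long half-cylinder. Then $\mathcal E(\tilde\phi)\le2b^2/t_\gamma\le c_1b^2/2$, and
$$E(f)=E(\tilde f)+\sum_{\rm long}(\mathcal E(\phi)-\mathcal E(\tilde\phi)).$$
The map $f\mapsto\tilde f$ is linear. If $\tilde f\in\mathcal H$, then (\ref{coercive}) gives
\begin{equation}\label{split}
E(f)\ge c_1\mathcal N(f)+c_1\sum_{\rm not\ long}(\mathcal E(\phi)+b^2)+\sum_{\rm long}\Big(\mathcal E(\phi)+\frac{c_1}2b^2\Big).
\end{equation}

On a half-cylinder which is not long, $\int\phi^2\le C(\mathcal E(\phi)+b^2)$. On a long one, the part of $\mathcal E(\phi)$ coming from $[0,1]$ is at least $c_2(\int_0^1\phi^2+\phi(1)^2)$, for an absolute $c_2\in(0,c_1/2]$. Extend $\phi|_{[1,t_\gamma]}$ at both ends by affine functions which reach $0$ after a distance $1/c_2$, and call the result $\phi_*$. Then
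$$\mathcal E(\phi)+\frac{c_1}2b^2\ge c_2\int_0^1\phi^2+\int\phi_*'^2 .$$
The function $\phi_*$ vanishes at the ends of an interval of length $L_\gamma=t_\gamma-1+2/c_2$. We require it to be orthogonal to the first $\lfloor rL_\gamma/\pi\rfloor$ Dirichlet eigenfunctions of this interval. Then $\int\phi_*'^2>r^2\int_1^{t_\gamma}\phi^2$ unless $\phi_*=0$.

Take $K\ge\max(K_0,2/c_2)$ large enough, and let $r\le\pi/K$. Then $L_\gamma\le\log(1/\ell_\gamma)+K$. By (\ref{split}), $E(f)>r^2\|f\|^2$ for all non-zero $f$ in a subspace of codimension at most
$$\operatorname{codim}\mathcal H+2\sum_{\gamma\ \mathrm{short}}\Big\lfloor\frac r\pi\Big(\log\frac1{\ell_\gamma}+K\Big)\Big\rfloor.$$
The min-max principle gives (\ref{upper}).

\subsubsection*{The lower bound.}
We refine Buser's test functions \cite[\S8.1]{Bu}. Under the hypothesis, the short geodesics are exactly the pants curves. Define $a_\gamma$ by $\ell_\gamma\cosh(a_\gamma+1)=1/e$, so that $a_\gamma\ge\log(1/\ell_\gamma)-2$.

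On each of the $2g-2$ pairs of pants, take the function which vanishes within distance $a_\gamma$ of each boundary curve $\gamma$, increases with slope $1$ for a further distance $1$, and equals $1$ elsewhere. Its Rayleigh quotient is at most $(3/e)/(2\pi-3/e)<\frac14$.

For $r>0$, let $\phi$ solve
$$\phi''+\Big(r^2-\frac1{4\cosh^2t}\Big)\phi=0,\qquad\phi(0)=0,\quad\phi'(0)=1 .$$
Its Pr\"ufer angle $\omega$, defined by $\tan\omega=r\phi/\phi'$ and $\omega(0)=0$, satisfies $\omega'=r-\sin^2\omega/(4r\cosh^2t)$. Hence $0\le\omega\le rt$, and
$$\omega(a_\gamma)\ge ra_\gamma-r\int_0^\infty\frac{t^2\,dt}{4\cosh^2t}\ge r\Big(\log\frac1{\ell_\gamma}-3\Big).$$
So $[0,a_\gamma]$ contains at least $\lfloor\frac r\pi(\log\frac1{\ell_\gamma}-3)\rfloor$ intervals between consecutive zeros of $\phi$. By (\ref{liouville}), each such interval gives a function with Rayleigh quotient $\frac14+r^2$ on each side of $\gamma$. The supports of all our test functions have disjoint interiors, and (\ref{lower}) follows. $\Box$

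\subsection{Proof of Theorem 1 and of the Corollary}
If $r<\pi/(\log^+(1/s)+K)$, every integer part in (\ref{upper}) vanishes, so $\lambda_{2g-2}>\frac14+r^2$. In the situation of the Corollary, let $r<n\pi/(\log(1/s)+K)$. Then $r\le\pi/K$, and every integer part is at most $n-1$. Thus
$$N_S(\tfrac14+r^2)\le2g-2+(n-1)(6g-6)\le k .$$
This proves both lower bounds.

For the upper bounds, take a surface with a pants decomposition whose $3g-3$ curves all have length $s$. Its systole is $s$. With $r=n\pi/(\log(1/s)-3)$, inequality (\ref{lower}) gives $N_S(\frac14+r^2)\ge2g-2+n(6g-6)>k$. This uses only $s<e^{-3}$, and the case $n=1$, $k=2g-2$ completes Theorem 1. $\Box$

\begin{remark}
The lower bound of Theorem 1 holds for every metric of curvature at most $-1$ on a closed surface of genus $g$. By Ahlfors' Schwarz lemma \cite{A}, such a metric is pointwise at most the hyperbolic metric in its conformal class. Its eigenvalues are therefore at least those of the hyperbolic metric, and its systole is at most that of the hyperbolic metric.
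\end{remark}

\section{Finite area surfaces with cusps}
Let $S$ have finite area and type $(g,n)$, with $n\ge1$. The cusp neighborhoods bounded by horocycles of length $2$ are embedded, and they are disjoint from each other and from the collars \cite[\S4.4]{Bu}. We add to $\mathcal T$ the neighborhoods bounded by horocycles of length $1$, and we keep the notation $S'=S\setminus\mathcal T$.

\subsection{Proof of Theorem 3}
We first show that $E(f)\ge c\int_{S'}f^2$ on a subspace of $H^1(S)$ of codimension at most $2g-2+n$, with $c$ as in Proposition 1. If not, the form $E(f)-c\int_{S'}f^2$ is negative definite on a space $\mathcal F\subset C_c^\infty(S)$ of dimension $2g-1+n$.

Choose a pants decomposition of $S$. Replace every cusp by a boundary geodesic of length $\ell$, keeping the other Fenchel--Nielsen coordinates, and double along the boundary. This gives a closed surface $\hat S_\ell$ of Euler characteristic $-2(2g-2+n)$. As $\ell\to0$, each half of $\hat S_\ell$ converges to $S$ on compact sets, through maps whose bi-Lipschitz constants tend to $1$ (compare \cite{C-C}). The indicator functions of the thick parts converge almost everywhere. So for small $\ell$, the corresponding form on $\hat S_\ell$ is negative definite on two disjointly supported copies of $\mathcal F$. This contradicts Proposition 1.

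We now repeat the proof of (\ref{upper}). A cusp is a half-cylinder $\{t<0\}$ whose circles have length $e^t$. With $\phi=e^{t/2}f_0$, formula (\ref{liouville}) becomes $\mathcal E(\phi)-\frac12b^2$, where $\mathcal E(\phi)=\int\phi'^2$. So (\ref{coercive}) still holds. We do not modify $f$ in the cusps, and each cusp adds a term $c_1(\mathcal E(\phi)+b^2)$ to (\ref{split}). This term is positive unless $\phi=0$.

Let $f_\infty$ be the function equal to $f_0$ in the cusps and to $0$ elsewhere, and let $r<\pi/(\log^+(1/s)+K)$. Then no orthogonality conditions are needed in the collars, and we obtain
\begin{equation}\label{cusp}
E(f)>r^2\big(\|f\|^2-\|f_\infty\|^2\big)
\end{equation}
for all non-zero $f$ in a subspace of codimension at most $2g-2+n$.

Finally let $f=f_1+f_2$, where $f_1$ and $f_2$ are combinations of eigenfunctions with eigenvalues in $[0,\frac14]$ and in $(\frac14,\frac14+r^2]$ respectively. For $\lambda>\frac14$, the equation $\phi''+(\lambda-\frac14)\phi=0$ has no non-zero square integrable solution on a half-line. So $(f_2)_\infty=0$, and $\|f_\infty\|\le\|f_1\|$. Therefore
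$$E(f)\le r^2\|f_2\|^2\le r^2\big(\|f\|^2-\|f_\infty\|^2\big).$$
By (\ref{cusp}), the space of such $f$ has dimension at most $2g-2+n$. Since the eigenvalue $0$ is not cuspidal, the statement about $\lambda^c_{2g-2+n}$ follows. The case $n=0$ is Theorem 1. $\Box$

\end{document}
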